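# Exact Simulation of the Ising Ferromagnet in Sub-linear Time: the Rising Field Algorithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a ferromagnetic Ising model in a positive external field can be sampled exactly without reading most of its edges. Suppose that the field is at least $h>0$ at each of $n$ vertices. Then a single spin can be drawn in an expected number of operations which depends only on $h$, and a whole configuration in $O_h(n\log n)$ expected operations. These bounds are uniform over graphs and non-negative couplings, and so hold at all temperatures and for unbounded degrees. The best previous bound in this regime is near-linear in the number of edges. The method expresses the magnetisation as the probability of surviving while the field is raised to infinity. The killing rate is itself the probability of a local event, which can be simulated recursively from a small random subset of the edges. We also estimate the free energy per vertex at a cost independent of the graph, and show that sub-linear sampling is impossible at zero field.

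**Keywords:** Exact simulation; Ising model; Local sampling; Poisson thinning; Random currents; Sub-linear algorithms.

## 1 Introduction

Models with pairwise interactions on large graphs are used throughout statistical physics, image analysis and the study of networks. The basic example is the Ising ferromagnet. Given a simple graph $G=(V,E)$ with $n\ge2$ vertices and $m$ edges, couplings $J_e>0$ and fields $h_v\ge0$, this is the distribution

$$
\mu(\sigma)\propto\exp\Big\{\sum_{uv\in E}J_{uv}\sigma_u\sigma_v+\sum_{v\in V}h_v\sigma_v\Big\},\qquad \sigma\in\{-1,+1\}^V. \tag{1}
$$

A sample consists of $n$ bits, whereas the model may have of order $n^2$ edges. This paper asks whether the cost of a sample can be governed by the size of the output rather than that of the input. Existing methods fall into three groups: Markov chain methods, edge sub-sampling methods and local samplers.

Markov chain methods cover all temperatures. Polynomial-time sampling goes back to Jerrum and Sinclair (1993) and Randall and Wilson (1999). The mixing bound of Guo and Jerrum (2018) also makes coupling from the past (Propp and Wilson, 1996) an exact polynomial-time method. For fields bounded away from zero, Feng, Guo and Wang (2023) obtained near-linear time on graphs of bounded degree. Chen and Zhang (2023) removed the degree restriction, giving an approximate sampler with cost $m\,\mathrm{polylog}(n)$ for fixed parameters. More recently, Feng, Guo and Yang (2026) have treated more general ferromagnetic two-spin systems, and Feng, Guo and Zhang (2026) have reached $\widetilde O(n^2)$ at zero field. None of these bounds is smaller than $m$.

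Edge sub-sampling methods make each step of a chain cheaper by visiting only randomly chosen interactions (Luijten and Blöte, 1995; Fukui and Todo, 2009; Zhang and De Sa, 2019). The cost of a step then depends on the total coupling at a vertex instead of its degree. That total can be large, however, and the number of steps has to be bounded separately.

Local samplers generate one spin by recursively generating a few others. Examples are given by Anand and Jerrum (2022), Liu, Wang, Yin and Yu (2025), Chen, Chen, Liu and Zhang (2026), and the preprint *Exact Local Sampling from Coupling Independence* (2026). They can be exact, with a cost independent of $n$. To our knowledge, none has a cost which is also independent of the degrees and couplings for the low-temperature ferromagnet.

We answer the question for every fixed positive field. The *Rising Field algorithm* draws one spin exactly in constant expected time, and all spins in expected time $O(n\log n)$. If the couplings are bounded below by a constant, an approximate sub-linear sampler can be obtained simply by fixing the spins of high degree to $+1$. That device is inexact, and it gives nothing when the couplings are inversely proportional to the degree, which is the scale on which dense models undergo their phase transition. Our method needs no assumption on the couplings and no mixing estimate. Every recursive call is made in a stronger field than its parent, and this is what makes the recursion terminate. Its constant grows very quickly as $h\to0$, so the contribution is a theoretical one.

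Section 2 gives the identity on which the method rests. Section 3 turns it into an algorithm, and Section 4 explains how to avoid reading most edges. The main result is Theorem 3 in Section 5. Sections 6 and 7 contain consequences, a lower bound and examples. The longer proofs are in the appendices.

## 2 Magnetisation as a Survival Probability

Except in the lower bound of Section 6, we assume the following.

**Condition 1.** *There is a known $h>0$ such that $h_v\ge h$ for every $v\in V$.*

Put $x_e:=\tanh J_e$. The algorithm will delete edges and increase fields. We therefore define an *instance* $I$ to be a set $E_I\subseteq E$ of *live* edges together with numbers $y_v\in(0,1]$, $v\in V$. Its distribution is

$$
\mu_I(\sigma)\propto\prod_{uv\in E_I}(1+x_{uv}\sigma_u\sigma_v)\prod_{v\in V}(1+y_v\sigma_v).
$$

Model (1) is the case $E_I=E$, $y_v=\tanh h_v$. A vertex with $y_v=1$ has spin $+1$ and is called *pinned*. For $\lambda\in(0,1)$, we say that $I$ has *level* $\lambda$ if $y_v\ge\lambda$ for all $v$.

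For $F\subseteq E_I$, let $\partial F$ be the set of vertices of odd degree in $F$. Given a *source set* $A\subseteq V$, call the elements of $\partial F\triangle A$ *defects*, and define the probability distribution

$$
P_A(F):=\frac1{Z_A}\prod_{e\in F}x_e\prod_{v\in\partial F\triangle A}y_v .
$$

Expanding the products in $\mu_I$ and summing over $\sigma$ gives the classical formula

$$
\langle\sigma_A\rangle_I:=\mathbb E_{\mu_I}\prod_{v\in A}\sigma_v=Z_A/Z_\emptyset. \tag{2}
$$

Fix a vertex $a$, and draw the following independently:

- two *replicas*, $F_1\sim P_{\{a\}}$ and $F_2\sim P_\emptyset$;
- a set $\xi$ which contains each live edge $e$ independently with probability $x_e^2$;
- a *mark* at each vertex $v$, present independently with probability $y_v^2$.

Let $C$ be the component of $a$ in $F_1\cup F_2\cup\xi$. Define

$$
\kappa(I,a):=\mathbb P\big(C\text{ contains no mark, and the two replicas have one defect in }C\text{ in total}\big). \tag{3}
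$$

Finally, let $I(t)$ be the instance with the same live edges as $I$ and with

$$
y_v(t)^2=\frac{e^{2t}y_v^2}{1-y_v^2+e^{2t}y_v^2},\qquad\text{so that}\qquad y_v'(t)=y_v(t)\big(1-y_v(t)^2\big). \tag{4}
$$

This multiplies every $\sinh h_v$ by $e^t$.

**Theorem 1.** *For every instance $I$ and vertex $a$,*

$$
\langle\sigma_a\rangle_I=\exp\Big\{-\int_0^\infty\kappa(I(t),a)\,dt\Big\}.
$$

*Proof.* See Appendix A. ∎

The identity is a form of the switching argument of Griffiths, Hurst and Sherman (1970) and Aizenman (1982). Two features make it useful for simulation. The rate $\kappa$ is a probability, and so is bounded whatever the graph. Moreover, the event in (3) fails as soon as one mark is found, so at level $\lambda$ only about $\lambda^{-2}$ vertices of $C$ need to be discovered.

## 3 Implementing the Rising Field Algorithm

The algorithm consists of several mutually recursive procedures. In this section they examine edges one at a time, and we prove each correct on the assumption that its calls are answered correctly. Theorem 2 removes that assumption. All calls use fresh randomness.

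### 3.1 Simulating Survival

The first procedure, $\mathsf{Coin}$, returns 1 with probability $\langle\sigma_a\rangle_I$. It uses Poisson thinning to simulate an event whose probability is the exponential of an integral (Beskos, Papaspiliopoulos and Roberts, 2006). Thinning remains exact when the rate is replaced at each proposed point by an independent bounded unbiased estimate (Pollock, Fearnhead, Johansen and Roberts, 2016, Section 4.1).

Write $\kappa(I,a)=(1-y_a^2)\kappa^\circ(I,a)$, where $\kappa^\circ$ is defined as in (3) with $a$ left unmarked. In Section 3.3 we construct a procedure $\mathsf{Explore}$ which returns 1 with probability $\kappa^\circ$.

Let $I$ have level $\lambda$, and let $\ell(t)$ be the solution of (4) started at $\lambda$. Then $I(t)$ has level $\ell(t)$. We use $\ell\in(\lambda,1)$ as the time variable, and write $I^\ell$ and $y_v^\ell$ accordingly.

> **Algorithm 1.** $\mathsf{Coin}(I,a,\lambda)$.
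>
> 1. Simulate a Poisson process on $(\lambda,1)$ with intensity $d\ell/\ell$.
> 2. At each point $\ell$, with probability $(1-(y_a^\ell)^2)/(1-\ell^2)$, call $\mathsf{Explore}(I^\ell,a,\ell)$.
> 3. Return 0 if some call returns 1. Otherwise return 1.

Since $d\ell/\ell=(1-\ell^2)\,dt$, the points at which a call returns 1 form a Poisson process with intensity $\kappa(I(t),a)\,dt$. By Theorem 1, the output is 1 with probability $\langle\sigma_a\rangle_I$.

### 3.2 Simulating Spins and Correlations

We shall also need coins for two-point correlations. For these we use the coupling of Edwards and Sokal (1988). Given $\sigma\sim\mu_I$, declare each live edge whose ends agree *open* with probability

$$
p_e:=1-e^{-2J_e}=2x_e/(1+x_e).
$$

Declare each vertex with spin $+1$ *anchored* with probability $g_v:=2y_v/(1+y_v)$. These choices are independent, and no other edges are open or vertices anchored. Given the open edges and anchors, each open cluster containing an anchor has spin $+1$, and the remaining clusters have independent uniform signs.

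The next procedure searches the cluster of $v$ until it finds an anchor or exhausts the cluster. The numbers $g_w$ always refer to the input instance.

> **Algorithm 2.** $\mathsf{Settle}(I,v,\lambda)$.
>
> 1. Begin an *attempt*: set $I'=I$ and discover $v$.
> 2. Whenever a vertex $w$ is discovered, pin it in $I'$. With probability $g_w$, declare the attempt *anchored* and go to Step 5.
> 3. While some discovered vertex $u$ has an edge $e=uw$ which is live in $I'$:
>    - (a) Make $e$ a *candidate* with probability $p_e$.
>    - (b) If $e$ is a candidate, declare it open if a fair coin shows heads or $\mathsf{Coin}(I',w,\lambda)=1$.
>    - (c) Delete $e$ from $I'$. If $e$ is open and $w$ is new, discover $w$.
> 4. Return *closed*, together with $I'$ and the set $C$ of discovered vertices.
> 5. With probability $1/2$ return *anchored*, together with $I'$. Otherwise discard the attempt and go to Step 1.

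**Proposition 1.** *The output of Algorithm 2 can be coupled with $\sigma\sim\mu_I$ so that the following hold conditionally on the output. If it is anchored, then $\sigma\sim\mu_{I'}$, and in particular $\sigma_v=+1$. If it is closed, then $\sigma$ is constant on $C$ with a uniform sign. Independently of this sign, the spins outside $C$ have their law under $\mu_{I'}$.*

*Proof.* Perform the same search in the Edwards–Sokal coupling conditioned on $\sigma_v=+1$. Conditioning an edge to be closed removes its interaction, and every discovered vertex has spin $+1$. The conditional law of $\sigma$ at each stage is therefore $\mu_{I'}$. The next edge is open with probability $p_e(1+\langle\sigma_w\rangle_{I'})/2$, and a new vertex is anchored with probability $g_w$. Thus an attempt has the law of the search given $\sigma_v=+1$.

An anchored search record can occur only when $\sigma_v=+1$. A closed record has equal probability jointly with either sign of $\sigma_v$, as is seen by flipping $C$. Removing the conditioning therefore weights anchored and closed records in the ratio $1:2$, which is the effect of Step 5. In the closed case all edges leaving $C$ have been removed, and the stated independence follows. ∎

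For $|A|\le2$ we now define a procedure $\mathsf{Corr}(I,A,\lambda)$.

- If $A=\emptyset$, return 1.
- If $A=\{a\}$, settle $a$, and return 1 exactly when the result is anchored.
- If $A=\{a,b\}$, settle $a$. If the result is closed, return 1 exactly when $b\in C$. Otherwise settle $b$ in $I'$, and return 1 exactly when this second result is anchored.

By Proposition 1, the output is 1 with probability $\langle\sigma_A\rangle_I$.

### 3.3 Simulating the Killing Event

Suppose that $F\sim P_A$ and that $e$ is live. Regard $e$ as a set of two vertices. Let $c_0=\langle\sigma_A\rangle$ and $c_1=\langle\sigma_{A\triangle e}\rangle$, both evaluated with $e$ deleted. By (2),

$$
P_A(e\in F)=\frac{x_ec_1}{c_0+x_ec_1}. \tag{5}
$$

Given the state of $e$, the remaining edges have law $P_{A\triangle e}$ if $e$ is present and $P_A$ if it is absent, in the instance without $e$.

An event of probability (5) is generated by the two-coin method (Gonçalves, Łatuszyński and Roberts, 2017). Each round is independently a *1-round* with probability $x_e/(1+x_e)$, and a *0-round* otherwise. In a $j$-round we call $\mathsf{Corr}$ for $c_j$, and stop with answer $j$ if it returns 1.

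The order of exploration must keep the source sets small. We achieve this by always continuing from a source when there is one.

> **Algorithm 3.** $\mathsf{Explore}(I,a,\ell)$.
>
> 1. Set $I_1=I_2=I$, $A_1=\{a\}$ and $A_2=\emptyset$. Discover $a$. Whenever any further vertex $w$ is discovered, stop and return 0 with probability $y_w^2$.
> 2. While some discovered vertex is unfinished in some replica $i$, choose $u\in A_i$ if $A_i\neq\emptyset$, and otherwise choose any such vertex $u$.
>    - (a) If $u$ has an edge $e=uw$ which is live in $I_i$, decide its state by (5) and delete it from $I_i$. If it is present, replace $A_i$ by $A_i\triangle e$, and discover $w$ if it is new.
>    - (b) If $u$ has no such edge, declare it *finished* in replica $i$. If $u\in A_i$, record a defect and remove $u$ from $A_i$.
> 3. If some discovered vertex $u$ has not yet been treated in this step, consider each edge $e\in E_I$ from $u$ to an undiscovered vertex, and discover that vertex with probability $x_e^2$. Then go to Step 2.
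> 4. Return 1 if exactly one defect has been recorded, and 0 otherwise.

**Proposition 2.** *Algorithm 3 calls $\mathsf{Corr}$ only for sets of size at most two, in instances of level $\ell$. It returns 1 with probability $\kappa^\circ(I,a)$.*

*Proof.* If $u\in A_i$ then $|A_i\triangle e|\le|A_i|$, and if $A_i=\emptyset$ then $|A_i\triangle e|=2$. Hence $A_i$ always consists of at most two discovered, unfinished vertices. Algorithm 3 changes no fields.

A vertex finished in replica $i$ is isolated in $I_i$, so its status as a defect is final. Removing it from $A_i$ divides all weights by the same constant. By induction, the unread part of replica $i$ has law $P_{A_i}$ in $I_i$.

Steps 1 and 3 reveal the marks and the relevant edges of $\xi$. If a mark is found, the event in (3) fails. Otherwise the discovered set at Step 4 is exactly $C$, and all its defects have been recorded. ∎

## 4 Sub-sampling the Edges

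These procedures discover few vertices, but a discovered vertex may have many edges. We now show that most edges can be passed over without being read, and without changing any distribution.

### 4.1 Access to the Graph

We assume that the neighbours of each vertex are stored in increasing order of label, with their couplings and the cumulative sums of those couplings. We also store $h_v$ and $d_v:=\sum_{e\ni v}x_e$. Each of the following counts as one operation:

- a memory access, a comparison, or an arithmetic operation on real numbers, including $\exp$, $\log$ and rounding;
- the generation of a uniform random variable;
- locating the entry of a list at which the cumulative coupling passes a given value.

When all couplings are equal, sorted adjacency arrays and degrees provide all the edge information in constant time, with no pre-processing. For general couplings, implementing the last operation by binary search adds a factor $O(\log n)$.

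Edges at a vertex are always examined in list order. An instance can therefore be represented by a common multiplier for the numbers $\sinh h_v$, a set of pinned vertices, and a *pointer* in each list. An edge is deleted when the pointer at either end has passed it. Since the lists are sorted, this is tested by comparing labels. Only changes from the original model are stored, and they are undone when no longer needed.

### 4.2 Skipping to the Next Candidate

Suppose that each live edge is to be made a candidate independently, with a probability $q_e$ computable from $J_e$. Suppose also that $q_e\le1-e^{-rJ_e}$ for some $r\ge2$.

Following Luijten and Blöte (1995), we jump along the list. Starting from the pointer, advance the cumulative coupling by an exponential variable of rate $r$. Call the entry reached a *hit*. If it is live, retain it as a candidate with probability $q_e/(1-e^{-rJ_e})$. The next jump starts from the end of that entry. Entries are then hit independently, with probabilities

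$$
1-e^{-rJ_e}\le \tfrac r2\big(1-e^{-2J_e}\big)\le r x_e . \tag{6}
$$

Each hit costs $O(1)$ operations, and entries which are not hit cost nothing.

This applies directly to Step 3 of Algorithm 2, with $q_e=p_e$ and $r=2$. It also applies to Step 3 of Algorithm 3, with $q_e=x_e^2$ and $r=2$.

### 4.3 Sub-sampling the Two-coin Method

For (5) we need to declare most edges absent without calling $\mathsf{Corr}$. This is possible because $\mathsf{Corr}$ sometimes succeeds for a reason that is visible in advance.

At level $\ell$, the first attempt of $\mathsf{Settle}$ is anchored at its starting vertex and accepted with probability $g_v/2\ge\ell/2$. Let the (at most two) calls to $\mathsf{Settle}$ within $\mathsf{Corr}$ realise these events as $\{U_j\le g_v/2\}$, where $U_1,U_2$ are independent uniform variables. Then $\mathsf{Corr}$ certainly returns 1 on the event

$$
\{U_1\le\ell/2,\ U_2\le\ell/2\},\qquad\text{which has probability }\ \varepsilon:=\ell^2/4. \tag{7}
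$$

In particular, $c_0,c_1\ge\varepsilon$.

Call a 0-round *free* if (7) occurs in it. The types of all rounds (1-round, free 0-round, other 0-round) can be drawn before any call is made. If a free round comes before the first 1-round, the answer is 0 whatever the calls return. We therefore make $e$ a candidate only when a 1-round comes first. This has probability

$$
q_e=\frac{x_e}{x_e+\varepsilon}\le1-e^{-x_e/\varepsilon}\le1-e^{-J_e/\varepsilon},
$$

which does not depend on the state of the exploration. Section 4.2 thus applies with $r=1/\varepsilon$.

For a candidate we run the rounds under their conditional law. There is first a geometric number of non-free 0-rounds, with continuation probability $(1-\varepsilon)/(1+x_e)$. Next comes a 1-round, and after it the rounds are unconditioned. In a non-free 0-round, $(U_1,U_2)$ is drawn conditionally on the failure of (7). The expected number of rounds is at most

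$$
\frac{1+x_e}{x_e+\varepsilon}+\frac{1+x_e}{\varepsilon}\le\frac4\varepsilon. \tag{8}
$$

## 5 Complexity of the Rising Field Algorithm

The cost depends on the work done within one call and on the size of the recursion tree. Some hits are wasted, because they fall on edges already deleted from the other end. To account for them, define

$$
s(I):=\max_{u\text{ unpinned}}\ \sum\big\{x_e:\ e\text{ lies beyond the pointer of }u\text{ and is deleted}\big\},
$$

with $s(I)=0$ if all vertices are pinned. The original model has $s=0$. Pinning vertices or applying (4) cannot increase $s$. Since $G$ is simple and $x_e\le1$, moving the pointers of $K$ vertices increases $s$ by at most $K$.

Define the *load* of a run to be the number of operations it performs outside calls to $\mathsf{Coin}$, plus $1+s(I')$ for each call it makes to $\mathsf{Coin}$ on an instance $I'$. Below, $B$ and $B'$ denote absolute constants.

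**Proposition 3.** *Let $I$ have level $\ell$, and suppose that calls to $\mathsf{Coin}$ are answered correctly. Then the expected load of $\mathsf{Settle}$ is at most $B\ell^{-3}(1+s(I))$, and that of $\mathsf{Explore}$ is at most $B\ell^{-16}(1+s(I))$. The attempt returned by $\mathsf{Settle}$ discovers at most $2/\ell$ vertices on average.*

*Proof.* See Appendix B. ∎

A single exploration may make many recursive calls. However, the levels increase along each branch of the recursion. As in the series of Wild (1951) for the Boltzmann equation, integrating over ordered times produces a factorial which outweighs the branching.

**Theorem 2.** *If $I$ has level $\lambda$, then $\mathsf{Coin}(I,a,\lambda)$ terminates almost surely and returns 1 with probability $\langle\sigma_a\rangle_I$. Its expected cost is at most $(1+s(I))\exp(B'\lambda^{-16})$.*

*Proof.* As in Anand and Jerrum (2022), we first truncate the recursion. Give the initial call to $\mathsf{Coin}$ depth 0, and let an ideal oracle answer every call at depth $k$ correctly. By Sections 3 and 4 and induction on $k$, the truncated algorithm terminates almost surely and every call has the correct output law.

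Let $W_j$ be the sum of $1+s(I')$ over the calls at depth $j$, and put $\Lambda(\lambda):=\int_\lambda^1B\ell^{-17}d\ell$. We claim that

$$
\mathbb E W_j\le(1+s(I))\,\frac{\Lambda(\lambda)^j}{j!},\qquad 0\le j\le k. \tag{9}
$$

This is clear for $j=0$. The calls generated by a Poisson point $\ell$ are made at level $\ell$. Applying the induction hypothesis to each of them, and then Proposition 3, gives

$$
\mathbb EW_j\le\int_\lambda^1 B\ell^{-16}(1+s(I))\,\frac{\Lambda(\ell)^{j-1}}{(j-1)!}\,\frac{d\ell}{\ell}
=(1+s(I))\frac{\Lambda(\lambda)^j}{j!}.
$$

Run the true and truncated algorithms with the same randomness. They coincide unless a call is made at depth $k$, and by (9) the probability of this tends to zero as $k\to\infty$. This proves termination and exactness.

By Proposition 3, a call on $I'$ at any level $\ell\ge\lambda$ performs on average $O((1+\Lambda(\lambda))(1+s(I')))$ operations outside its own recursive calls. Summing (9), the expected cost of every truncated algorithm is

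$$
O\big((1+\Lambda(\lambda))\,e^{\Lambda(\lambda)}(1+s(I))\big).
$$

Fatou's lemma gives the same bound for the true algorithm. Finally, $\Lambda(\lambda)\le B\lambda^{-16}$. ∎

### 5.1 Overall Complexity

To sample several spins we condition successively. Conditioning a single spin to be $-1$ would create negative fields at its neighbours, so in that case we remove its entire cluster.

> **Algorithm 4.** The Rising Field algorithm.
>
> Start with the instance $I$ given by (1), and set $\lambda=\tanh h$. For each requested vertex $v$ whose spin is not yet assigned:
>
> 1. Run $\mathsf{Settle}(I,v,\lambda)$. Set $\sigma_v=+1$ if the result is anchored, and choose $\sigma_v$ uniformly if it is closed.
> 2. If $\sigma_v=+1$, discard the search and pin $v$ in $I$.
> 3. If $\sigma_v=-1$, assign $-1$ to all of $C$ and replace $I$ by $I'$.

**Theorem 3.** *Suppose that Condition 1 holds, and let $M(h):=\exp\{B''(\tanh h)^{-16}\}$, where $B''$ is a sufficiently large absolute constant. For every graph and all couplings:*

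*(a) Algorithm 4 samples the spins of any $k$ vertices exactly from their joint law under $\mu$, at expected cost at most $M(h)k^2$.*

*(b) If the vertices with $d_v>3\lambda^{-1}\log n$ are processed first, Algorithm 4 samples exactly from $\mu$ at expected cost at most $M(h)\,n\log n$.*

*Proof.* Given the information retained so far, the unassigned spins have their law under the current $\mu_I$. Indeed, Step 2 retains only the event $\sigma_v=+1$, and Step 3 is covered by Proposition 1. Together with Theorem 2, this proves exactness.

By Proposition 3 and Theorem 2, the conditional expected cost of processing one vertex is at most $(1+s(I))\exp(O(\lambda^{-16}))$. It remains to bound $\mathbb E\,s(I)$.

For (a), pointers are moved permanently only in Step 3. By Proposition 3, at most $2k/\lambda$ pointers are moved on average. Hence $\mathbb E\,s(I)\le2k/\lambda$ at every stage.

For (b), sum out the spins in the Edwards–Sokal coupling of $\mu$. Conditionally on all other edges and anchors, an edge $e$ is open with probability at least $p_e/(2-p_e)=x_e$. Likewise, a vertex $w$ is anchored with probability at least $g_w/(2-g_w)=y_w\ge\lambda$. These variables therefore stochastically dominate independent ones with probabilities $x_e$ and $\lambda$. A vertex with an open edge to an anchor has spin $+1$, and so

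$$
\mu(\sigma_v=-1)\le\prod_{e\ni v}(1-\lambda x_e)\le e^{-\lambda d_v}.
$$

Put $D=3\lambda^{-1}\log n$. With probability at least $1-n^{-2}$, every vertex with $d_v>D$ receives $+1$. On that event $s(I)=0$ while these vertices are being processed. Afterwards they are all pinned, so $s(I)\le D$. In all cases $s(I)\le n$. Hence $\mathbb E\,s(I)\le D+1$ at every stage. Ordering the vertices costs $O(n)$, and (b) follows. ∎

Writing down a configuration takes $n$ operations, so part (b) is optimal in $n$ up to the logarithm. Table 1 summarises the comparison.

**Table 1.** Cost of sampling in a fixed positive field.

| Method | Degrees | Output | Cost |
|---|---|---|---|
| Feng, Guo and Wang (2023) | bounded | all spins | $\widetilde O(n)$ |
| Chen and Zhang (2023) | arbitrary | all spins, approximate | $\widetilde O(n+m)$ |
| Theorem 3(b) | arbitrary | all spins, exact | $O(n\log n)$ |
| Theorem 3(a) | arbitrary | one spin, exact | $O(1)$ |

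## 6 Further Theoretical Properties

The local sampler also estimates the normalising constant. Let $Z:=1/\mu(\sigma\equiv+1)$, which is the partition function when the all-plus configuration is given weight one.

**Corollary 1.** *Under Condition 1, $n^{-1}\log Z$ can be estimated to within $\delta\in(0,1)$, with probability at least $3/4$, at expected cost $O(M(h)\delta^{-2})$. In particular, $Z$ can be estimated to within a factor $e^{\pm\eta}$, for $\eta\in(0,1)$, at expected cost $O(M(h)n^2\eta^{-2})$.*

*Proof.* Let $I_v$ be the original model with all vertices of label less than $v$ pinned. This instance needs no storage beyond $v$, and $s(I_v)=0$. Put $b_v=(1-\langle\sigma_v\rangle_{I_v})/2\le1/2$. By the chain rule, $\log Z=-\sum_v\log(1-b_v)$.

One call to $\mathsf{Coin}$ and a fair coin give an event of probability $b_v$. Choose $v$ uniformly, and let $N$ count the occurrences of this event before its first failure. Then $\sum_{j=1}^N1/j$ has conditional mean $\sum_{j\ge1}b_v^j/j=-\log(1-b_v)$. Its second moment is at most $\mathbb EN^2\le3$, and it uses at most two calls on average. Average $\lceil12\delta^{-2}\rceil$ independent copies and apply Chebyshev's inequality. For the last assertion take $\delta=\eta/n$. ∎

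The next result shows that Condition 1 cannot be dropped, even for approximate sampling.

**Proposition 4.** *Let $k\ge3$, let $2k$ divide $n$, and let all fields equal $h\in[0,1/(2k)]$. Suppose that an algorithm samples to total variation error at most $1/20$ on every $(k-1)$-regular graph with $n$ vertices and all couplings equal to $k+3$. Then on some such graph it reads at least $m/8$ list entries on average.*

*Proof.* See Appendix C. ∎

Taking $k=n/2$ shows that $\Omega(n^2)$ operations are needed at zero field. Taking $k$ of order $1/h$ gives a lower bound of order $n/h$ for small $h\ge1/n$.

## 7 Examples

The following examples are analytical. We report no numerical experiments.

### 7.1 A Single Edge

Take two vertices $a,b$ with a common value $y$, joined by an edge with parameter $x$. Then $\langle\sigma_a\rangle=y(1+x)/(1+xy^2)$.

The first replica always has one defect, and it contains the edge with probability $x/(1+x)$. The event in (3) requires the second replica to be empty, which has probability $1/(1+xy^2)$. It also requires $a$ to be unmarked, and $b$ to be unmarked if it lies in $C$. Hence

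$$
\kappa=\frac{1-y^2}{1+xy^2}\left[\frac{1-x^2y^2}{1+x}+\frac{x(1-y^2)}{1+x}\right]=(1-y^2)\,\frac{1-xy^2}{1+xy^2}.
$$

This equals $y(1-y^2)\,\partial_y\log\langle\sigma_a\rangle$, in agreement with Theorem 1.

### 7.2 Dense Graphs at Low Temperature

Let $G$ be any graph with of order $n^2$ edges, and let $J_e=\beta/n$, with $\beta$ and the common field $h>0$ fixed. Every spin is $-1$ with probability bounded away from zero, so none can be fixed in advance. For large $\beta$ and small $h$, single-site dynamics is metastable even on the complete graph (Cassandro, Galves, Olivieri and Vares, 1984), and making its steps cheaper does not help.

Theorem 3 gives an exact sample for every $\beta$, and on average it reads a fraction $O(n^{-1}\log n)$ of the edges.

## 8 Conclusions

In a fixed positive field, the Ising ferromagnet can be sampled exactly at a cost which is nearly linear in the number of vertices. The number of edges and the temperature play no part in the bound. A single spin can be sampled at a cost which does not depend on the graph at all.

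The main limitation is the dependence on the field. Our upper bound is exponential in a power of $1/h$, which we have not tried to optimise, while Proposition 4 forces only linear growth. We do not know whether a single spin can be sampled at a cost polynomial in $1/h$, uniformly over graphs. The factor $\log n$ in Theorem 3(b) comes only from hits on deleted edges, and it may be removable.

The recursion uses little that is special to this model beyond Theorem 1 and the ability to explore locally. It would be interesting to find other models in which the logarithmic derivative of a marginal, along a path to a trivial model, is the probability of a local event.

## References

Aizenman, M. (1982). Geometric analysis of $\varphi^4$ fields and Ising models. *Comm. Math. Phys.* **86**, 1–48.

Anand, K. and Jerrum, M. (2022). Perfect sampling in infinite spin systems via strong spatial mixing. *SIAM J. Comput.* **51**, 1280–1295.

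Beskos, A., Papaspiliopoulos, O. and Roberts, G. O. (2006). Retrospective exact simulation of diffusion sample paths with applications. *Bernoulli* **12**, 1077–1098.

Cassandro, M., Galves, A., Olivieri, E. and Vares, M. E. (1984). Metastable behavior of stochastic dynamics: a pathwise approach. *J. Stat. Phys.* **35**, 603–634.

Chen, X., Chen, Z., Liu, K. and Zhang, X. (2026). Subquadratic counting via perfect marginal sampling. arXiv:2604.02235.

Chen, X. and Zhang, X. (2023). A near-linear time sampler for the Ising model with external field. *Proc. ACM-SIAM Symposium on Discrete Algorithms*.

Edwards, R. G. and Sokal, A. D. (1988). Generalization of the Fortuin–Kasteleyn–Swendsen–Wang representation and Monte Carlo algorithm. *Phys. Rev. D* **38**, 2009–2012.

*Exact Local Sampling from Coupling Independence* (2026). arXiv:2612.31093.

Feng, W., Guo, H. and Wang, J. (2023). Swendsen–Wang dynamics for the ferromagnetic Ising model with external fields. *Inform. and Comput.* **294**.

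Feng, W., Guo, H. and Yang, Y. (2026). Fast counting and sampling for ferromagnetic two-spin systems. arXiv:2607.05248.

Feng, W., Guo, H. and Zhang, Y. (2026). An $\widetilde O(n^2)$-time sampler for zero-field ferromagnetic Ising models. arXiv:2609.26197.

Fukui, K. and Todo, S. (2009). Order-$N$ cluster Monte Carlo method for spin systems with long-range interactions. *J. Comput. Phys.* **228**, 2629–2642.

Gonçalves, F. B., Łatuszyński, K. and Roberts, G. O. (2017). Barker's algorithm for Bayesian inference with intractable likelihoods. *Braz. J. Probab. Stat.* **31**, 732–745.

Griffiths, R. B., Hurst, C. A. and Sherman, S. (1970). Concavity of magnetization of an Ising ferromagnet in a positive external field. *J. Math. Phys.* **11**, 790–795.

Guo, H. and Jerrum, M. (2018). Random cluster dynamics for the Ising model is rapidly mixing. *Ann. Appl. Probab.* **28**, 1292–1313.

Jerrum, M. and Sinclair, A. (1993). Polynomial-time approximation algorithms for the Ising model. *SIAM J. Comput.* **22**, 1087–1116.

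Klausen, F. R. (2022). On monotonicity and couplings of random currents and the loop-O(1)-model. *ALEA* **19**.

Lis, M. (2017). The planar Ising model and total positivity. *J. Stat. Phys.* **166**, 72–89.

Liu, H., Wang, C., Yin, Y. and Yu, Y. (2025). Local Gibbs sampling beyond local uniformity. Preprint.

Luijten, E. and Blöte, H. W. J. (1995). Monte Carlo method for spin models with long-range interactions. *Int. J. Mod. Phys. C* **6**, 359–370.

Pollock, M., Fearnhead, P., Johansen, A. M. and Roberts, G. O. (2016). Quasi-stationary Monte Carlo and the ScaLE algorithm. arXiv:1609.03436.

Propp, J. G. and Wilson, D. B. (1996). Exact sampling with coupled Markov chains and applications to statistical mechanics. *Random Structures Algorithms* **9**, 223–252.

Randall, D. and Wilson, D. (1999). Sampling spin configurations of an Ising system. *Proc. ACM-SIAM Symposium on Discrete Algorithms*.

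Wild, E. (1951). On Boltzmann's equation in the kinetic theory of gases. *Proc. Cambridge Philos. Soc.* **47**, 602–609.

Zhang, R. and De Sa, C. (2019). Poisson-minibatching for Gibbs sampling with convergence rate guarantees. *Advances in Neural Information Processing Systems* **32**.

## Appendix A: Proof of Theorem 1

Let $D_i$ be the defect set of replica $i$. Differentiating (2) along (4) gives

$$
\frac{d}{dt}\log\langle\sigma_a\rangle_{I(t)}=\sum_{u\in V}(1-y_u^2)\big[\mathbb P(u\in D_1)-\mathbb P(u\in D_2)\big], \tag{10}
$$

where everything on the right refers to $I(t)$. We show that this sum equals $\kappa(I(t),a)$.

Add a ghost vertex, joined to each $u\in V$ by an edge $f_u$ with $x_{f_u}:=y_u$. Put $\eta_i=F_i\cup\{f_u:u\in D_i\}$. Then $\eta_2$ ranges over the even subgraphs of the enlarged graph, and $\eta_1$ over the subgraphs whose only odd vertex in $V$ is $a$. Each has probability proportional to the product of its edge parameters. Let

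$$
\omega=\eta_1\cup\eta_2\cup\xi\cup\{f_u:u\text{ is marked}\},\qquad \Delta=\eta_1\triangle\eta_2.
$$

The graph $\omega$ is the trace of a double random current. The following calculation is a known property of that model; compare Lis (2017) and Klausen (2022).

Consider the probability of a triple $(\omega,\Delta,\eta_2)$, one edge at a time.

- An edge of $\Delta$ contributes $x_e$, whichever replica contains it.
- An edge of $\omega\setminus\Delta$ lies either in both replicas, or in neither and has been added independently. It contributes $x_e^2$ in both cases.
- An edge outside $\omega$ contributes $1-x_e^2$.

The product does not depend on $\eta_2$. Hence, given $(\omega,\Delta)$, the graph $\eta_2$ is uniform among the even subgraphs of $\omega$.

Now consider $\mathbf 1\{f_u\in\eta_1\}-\mathbf 1\{f_u\in\eta_2\}$. It vanishes unless $f_u\in\Delta$. If $f_u\in\Delta$ lies on a cycle of $\omega$, taking the symmetric difference of $\eta_2$ with that cycle reverses the sign, so the conditional mean is zero. If $f_u$ lies on no cycle of $\omega$, it belongs to no even subgraph, and so $f_u\notin\eta_2$. Therefore

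$$
\mathbb P(u\in D_1)-\mathbb P(u\in D_2)=\mathbb P(f_u\in\eta_1\text{ and }f_u\text{ lies on no cycle of }\omega).
$$

Let $C(u)$ be the component of $u$ in $F_1\cup F_2\cup\xi$. The event on the right says that $u\in D_1$, and that no other vertex of $C(u)$ is marked or is a defect of either replica. It is independent of the mark at $u$. The factor $1-y_u^2$ in (10) thus adds the requirement that $u$ be unmarked.

Every component contains an even number of vertices of $D_2$. It contains an odd number of vertices of $D_1$ exactly when it contains $a$. The $u$th term of (10) is therefore the probability that $C$ is unmarked, $D_1\cap C=\{u\}$ and $D_2\cap C=\emptyset$. By the same parity statements, these events partition the event in (3). Hence (10) equals $\kappa(I(t),a)$.

As $t\to\infty$, every $y_v(t)$ tends to 1, and so $\langle\sigma_a\rangle_{I(t)}\to1$. Integrating (10) completes the proof. ∎

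## Appendix B: Proof of Proposition 3

Write $s=s(I)$, and let $\lesssim$ denote inequality up to an absolute constant.

**A common estimate.** Consider either one attempt of $\mathsf{Settle}$ or one replica within $\mathsf{Explore}$. Let $K$ be the total number of vertices discovered in that attempt or exploration. For the analysis, regard list entries as being processed one at a time, including those which are skipped. Let $K_e$ be the number of vertices discovered when $e$ is processed, and put $w_e=1+s+K_e$. Any instance passed to a subroutine at that moment satisfies $1+s(\cdot)\le w_e$, and it can be set up in $O(w_e)$ operations.

Call a live edge a *success* if it is found to be open (in $\mathsf{Settle}$) or present (in $\mathsf{Explore}$). Suppose that, given the past, each live edge is a success with probability at least $cx_e$. Successes are distinct edges between discovered vertices, so there are at most $K^2$ of them. Since $w_e$ is determined by the past,

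$$
\mathbb E\sum_{e\text{ live}}x_ew_e\le\frac1c\,\mathbb E\sum_{e\text{ a success}}w_e\lesssim\frac{1+s}{c}\,\mathbb EK^3. \tag{11}
$$

Here and below, sums are over processed entries.

The list of a vertex pinned in $I$ is never scanned. Discovering such a vertex ends the search, and Algorithm 1 never calls $\mathsf{Explore}$ at a pinned root, so we disregard that case. Every other list is traversed at most once. Hence

$$
\sum_{e\text{ already deleted}}x_e\le K(s+K). \tag{12}
$$

By (6), replacing $x_e$ with the indicator of a hit in (11) or (12) multiplies the expectation by at most $r$. Apart from the work caused by hits, the bookkeeping costs $O(K)$.

**The procedure $\mathsf{Settle}$.** Each discovered vertex ends the attempt with probability at least $\ell$. Hence $\mathbb EK\le1/\ell$ and $\mathbb EK^3\lesssim\ell^{-3}$. A live edge is open with probability at least $p_e/2\ge x_e/2$, so we may take $c=1/2$ and $r=2$. A live hit contributes $O(w_e)$ to the load, and any other hit contributes $O(1)$. By (11) and (12), an attempt has expected load $\lesssim\ell^{-3}(1+s)$.

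Attempts are independent, and each is accepted with probability at least $1/2$. Wald's identity gives the asserted bound on the load. It also shows that the expected number of vertices discovered over all attempts, and so in the accepted one, is at most $2/\ell$.

**The procedure $\mathsf{Corr}$.** There are at most two calls to $\mathsf{Settle}$. The first increases $s$ by at most $2/\ell$ on average. The expected load is therefore $\lesssim\ell^{-4}(1+s)$. Conditioning on the failure of (7) multiplies this by at most $1/(1-\varepsilon)\le4/3$.

**The procedure $\mathsf{Explore}$.** Each discovered vertex after the first ends the run with probability at least $\ell^2$, so $\mathbb EK^3\lesssim\ell^{-6}$. Since $c_1\ge\varepsilon$ and $c_0+x_ec_1\le2$, equation (5) allows $c=\varepsilon/2$. Here $r=1/\varepsilon$.

By (8) and the bound for $\mathsf{Corr}$, a live hit has conditional expected load $\lesssim\varepsilon^{-1}\ell^{-4}w_e$. By (11), the live hits in the two replicas contribute

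$$
\lesssim\ \frac1\varepsilon\cdot\frac{\ell^{-4}}{\varepsilon}\cdot\frac{(1+s)\,\ell^{-6}}{\varepsilon}\ \lesssim\ \ell^{-16}(1+s).
$$

By (12), the other hits contribute $\lesssim\varepsilon^{-1}\ell^{-4}(1+s)$.

Finally, Step 3 traverses only parts of lists which have already been traversed in the first replica. It uses $r=2$ and spends $O(1)$ operations on each hit, so its cost is also bounded by (11) and (12). ∎

## Appendix C: Proof of Proposition 4

Divide the vertices into blocks of size $2k$. Label the vertices of a block $(i,j)$, with $1\le i\le k$ and $j\in\{0,1\}$, in lexicographic order. Let $G_0$ consist of two disjoint cliques in each block, one for each value of $j$.

For a given block and a pair $i<i'$, define a *crossed* graph by replacing the edges $(i,0)(i',0)$ and $(i,1)(i',1)$ with $(i,0)(i',1)$ and $(i,1)(i',0)$. This changes the neighbour recorded in exactly four list entries. The lists remain sorted, and all other stored data are unchanged. There are $m/2$ possible crossings, and their sets of four entries are disjoint.

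Fix a crossing, and let $H$ be the event that $(1,0)$ and $(1,1)$ have different spins in its block.

In $G_0$ these two spins are independent. Flipping an entire clique changes the weight of a configuration by a factor of at most $e^{2hk}\le e$. Each spin therefore takes each value with probability at least $1/(1+e)$, and so

$$
\mu(H)\ge2e/(1+e)^2>0.39.
$$

In the crossed graph the block is connected, because $k\ge3$. Every non-constant configuration of the block then has weight at most $e^{-2(k+3)}$ times that of the all-plus configuration. Hence $\mu(H)\le4^ke^{-2(k+3)}<0.01$.

The algorithm's output thus lies in $H$ with probability at least $0.34$ on $G_0$, and at most $0.06$ on the crossed graph. With the same random numbers, the two runs coincide until one of the four changed entries is read. On $G_0$, the algorithm must therefore read one of these entries with probability at least $0.28$. Summing over the $m/2$ crossings gives at least $0.14m>m/8$ entries on average. ∎
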